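\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Paragraph}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\AC}{\mathrm{AC}^0}
\newcommand{\NC}{\mathrm{NC}^1}
\newcommand{\MOD}{\mathrm{MOD}}
\newcommand{\LPN}{\mathrm{LPN}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\expected}{\mathbb{E}}
\newcommand{\defect}{\mathrm{def}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Passive Learning of Constant-Depth Circuits with Parity Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Constant-depth circuits with parity gates can be learned under the uniform distribution in quasi-polynomial time using membership queries.
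We study whether random examples suffice, a question left open by Carmosino, Impagliazzo, Kabanets and Kolokolova.
We show that they do not, unless learning parity with noise (LPN) can be solved in quasi-polynomial time for every constant noise rate below $1/2$.
To this end, we construct an explicit $\AC$ function $g$ such that $x\mapsto g(Ax)$, for a random binary matrix $A$, is a weak pseudorandom function whose security is at least a fixed power of that of LPN.
This yields subexponentially secure weak pseudorandom functions in $\AC\circ\MOD_2$, as sought by Akavia, Bogdanov, Guo, Kamath and Rosen, from subexponential hardness of LPN.
It also yields pseudorandom functions in $\NC$ from LPN with constant noise, where inverse-polynomial noise was required before.
The learning result extends to counting modulo any prime.
\end{abstract}

\section{Introduction}

Constant-depth circuits are among the richest classes of functions for which nontrivial learning algorithms are known.
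These algorithms come in two kinds. A \emph{passive} learner sees the values of the target on uniformly random inputs, whereas an \emph{active} learner chooses the inputs itself.
The class $\AC$ can be learned passively in quasi-polynomial time~\cite{LMN}.
For the class $\AC[q]$, which also has gates counting modulo a prime $q$, Carmosino, Impagliazzo, Kabanets and Kolokolova~\cite{CIKK} gave an active quasi-polynomial algorithm.
They left open whether there is a passive one.

The question has a cryptographic counterpart.
A \emph{weak pseudorandom function} is a keyed function whose values on random inputs look random.
Akavia, Bogdanov, Guo, Kamath and Rosen~\cite{ABGKR} asked how simple such a function can be if it is to resist attacks well beyond quasi-polynomial time.
Since $\AC$ is too weak, they proposed to add a single layer of parity gates and to use $x\mapsto g(Ax)$, where $g$ is a fixed $\AC$ function and the matrix $A$ is the key.
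To our knowledge, no construction in this class, or in all of $\AC[2]$, has been shown to have more than quasi-polynomial security under a standard assumption.

The natural assumption for both questions is hardness of \emph{learning parity with noise} (LPN).
The obstacle is the noise. A learner is promised exact labels, and it may inspect far more examples than the target has gates.
We therefore need a small deterministic circuit whose labels can be simulated, with an exponentially small error, from labels of which a constant fraction is wrong.

Our approach has a parallel in the work of Michaliszyn and Otop on limit-average automata~\cite{MO}.
Since an infinite word cannot be shown to a learner, they label a finite prefix with the \emph{conditional expected value} of the automaton over all continuations.
These values settle along almost every word, as the run enters a bottom component.
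We label examples in the same way, and we let the prefix grow one letter at a time.
If one more letter changes the conditional expected value only slightly, then a noisy copy of this letter is enough to generate the new label exactly.
Large changes cannot be avoided altogether. However, as in the passive lower bound of~\cite{MO}, a small automaton can confine them to an event too rare to occur in the sample.

\Paragraph{Our contributions}
We start by defining the \emph{defect} of a function $g$, which measures how abruptly its conditional expected values change.
We show that if the defect is small, then $x\mapsto g(Ax)$ is pseudorandom under LPN (Lemma~\ref{l:noise}).

Then we construct circuits of depth five and polynomial size with exponentially small defect (Theorem~\ref{t:circuit}).
The construction works for every constant noise rate, however close to $1/2$.

Combining the two gives our main theorem (Theorem~\ref{t:main}), which answers both questions.
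There are weak pseudorandom functions of the form $g(Ax)$ whose security is at least a fixed power of the security of LPN (Corollary~\ref{c:wprf}).
Moreover, passive learning of $\AC[q]$ circuits of depth six and size $N$ in quasi-polynomial time, or in time $2^{N^{o(1)}}$, would solve LPN over $\F_q$ within a bound of the same type (Theorem~\ref{t:learning}).
We also derive consequences for pseudorandom functions in $\NC$ and for finite automata.
The hardness results are conditional, as they must be short of proving $\mathrm{P}\neq\mathrm{NP}$.
We do not claim that the depth is optimal, and the exponent in the size of our circuits depends on the noise rate.

\Paragraph{Related work}
Kharitonov~\cite{Kharitonov} proved a quasi-polynomial lower bound for learning $\AC$, assuming subexponential hardness of factoring.
Arguments of this kind apply to active learners as well, and so by~\cite{CIKK} they cannot give more for $\AC[q]$.
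Superpolynomial lower bounds are known for depth-three circuits under the uniform distribution~\cite{DV} and for decision trees under arbitrary distributions~\cite{Vardi}. Both problems are solvable in quasi-polynomial time.

The candidate function of~\cite{ABGKR} was broken in quasi-polynomial time by Bogdanov and Rosen~\cite{BR}.
Boyle et al.\ gave a candidate in $\AC[2]$ based on a new, variable-density variant of LPN~\cite{BCGIKS20}.
They also gave further candidates, including one in $\AC\circ\MOD_2$, which they analyzed against particular families of attacks~\cite{BCGIKS21}.

Banerjee, Peikert and Rosen~\cite{BPR} removed the noise from lattice problems by rounding, and Kim~\cite{Kim} reduced the required modulus by deriving each noise term from an earlier output.
For LPN, Yu and Steinberger~\cite{YS} obtained randomized pseudorandom functions of almost constant depth.
The closest work to ours is that of Ding, Jain and Komargodski.
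They derandomize the noise recursively and obtain weak~\cite{DJK25} and strong~\cite{DJK26} pseudorandom functions of logarithmic depth from LPN with noise rate $n^{-\epsilon}$.
We share with~\cite{BPR,Kim,DJK25} the plan of making a deterministic function statistically close to a noisy one.
Our reduction is a standard hybrid argument, applied along the Doob martingale of $g$.
Martingales that settle through small relative steps are familiar from coding with feedback~\cite{Horstein}.

\section{The setting}

We fix a prime $q$ and a rational number $\gamma\in(0,1)$. All constants, including those in the asymptotic notation, may depend on them.
The alphabet is $\Sigma=\F_q$, and $v[j]$ is the $j$-th letter of a word $v$, counted from $1$.
Random words, vectors and matrices are uniform.
A \emph{$p$-coin} is a random bit equal to $1$ with probability $p$.
We let algorithms toss coins with rational $p$, as these can be simulated with an exponentially small error.

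\Paragraph{Circuits}
Gates have unbounded fan-in, negations do not count towards depth, and the size of a circuit is the number of its wires and inputs.
A $\MOD_q$ gate tests whether the sum of its inputs is divisible by $q$.
The class $\AC$ consists of circuits of constant depth and polynomial size with AND and OR gates.
In $\AC[q]$ we also allow $\MOD_q$ gates, and in $\AC\circ\MOD_q$ we allow them only in the layer next to the inputs.
A circuit over words $v\in\Sigma^k$ has as its inputs the tests $v[j]=\sigma$.

\Paragraph{Distinguishing problems}
The \emph{advantage} of an algorithm in distinguishing two sources of examples is the absolute difference of its probabilities of acceptance.
A distinguishing problem has \emph{security} $S(n)$ if every algorithm with running time $S(n)$ has advantage below $1/S(n)$ for all large $n$.
Our reductions are uniform, so they apply to non-uniform adversaries as well.

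In the problem $\LPN_{q,\gamma}$, a secret $s\in\F_q^n$ is drawn at random.
A \emph{noisy example} is a pair $(x,y)$, where $x\in\F_q^n$ is random, and $y$ is $\ip{s}{x}$ with probability $\gamma$ and a fresh random letter otherwise.
The task is to distinguish independent noisy examples from random pairs.
For $q=2$ this is the usual LPN problem with noise rate $(1-\gamma)/2$.
It is polynomially equivalent to finding $s$~\cite{BFKL,Regev}, and the best known running time is $2^{O(n/\log n)}$~\cite{BKW}.

\Paragraph{The two problems}
For $g\colon\Sigma^k\to\{0,1\}$ and $A\in\F_q^{k\times n}$ we define $f_A(x)=g(Ax)$.
The \emph{distinguishing problem for $f_A$} is as follows.
The matrix $A$ is drawn at random and kept secret.
The task is to distinguish examples $(x,f_A(x))$, with $x$ random, from examples labeled with independent $\expected(g)$-coins.
If $\expected(g)=1/2$ and this problem has security $S$, then $f_A$ is a \emph{weak pseudorandom function} with security $S$.
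(On $m$ examples, independent fair labels are within statistical distance $m^2q^{-n}$ of the labels of a random function.)

\begin{problem}[Simple weak pseudorandom functions]\label{p:wprf}
For $q=2$, find $g$ in $\AC$ such that $f_A$ is a weak pseudorandom function with security $2^{n^{\Omega(1)}}$.
\end{problem}

A \emph{predictor} for a class of Boolean functions is given a bound $N$ on the size of the target and access to random labeled examples.
It then has to guess the label of a fresh random input.
Its \emph{success} is the probability of a correct guess for the worst target.
A PAC learner for the uniform distribution gives a predictor with success $2/3$, regardless of the form of its hypotheses. The running time then includes one evaluation of the hypothesis.

\begin{problem}[Passive learning]\label{p:learning}
Is there, for every constant depth, a quasi-polynomial-time predictor with success $2/3$ for $\AC[q]$ circuits of that depth?
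\end{problem}

\section{Removing the noise}

Consider $g\colon\Sigma^k\to\{0,1\}$. For a word $u$ of length at most $k$, let
\[
p(u)=\expected\bigl(g\mid u\Sigma^{k-|u|}\bigr).
\]
If $|u|<k$, then $p(u)$ is the average of $p(u\sigma)$ over $\sigma\in\Sigma$.
We would like each letter to change the probabilities of both labels by at most a $\gamma$ fraction.
The \emph{defect at $u$} is the amount by which this fails:
\[
\delta(u)=\max\Bigl(0,\ \max_{\sigma\in\Sigma}|p(u\sigma)-p(u)|-\gamma\min\bigl(p(u),1-p(u)\bigr)\Bigr).
\]
The \emph{defect of $g$} is $\defect(g)=\sum_{j=0}^{k-1}\expected_{u\in\Sigma^j}\,\delta(u)$.

\begin{lemma}\label{l:noise}
Assume that an algorithm $\mathcal{D}$ uses $m$ examples and has advantage $\epsilon$ in the distinguishing problem for $f_A$.
Then there is an algorithm for $\LPN_{q,\gamma}$ that uses $m$ examples and has advantage at least
\[
\frac1k\Bigl(\epsilon-2m\bigl(\defect(g)/\gamma+kq^{-n}\bigr)\Bigr).
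\]
It runs $\mathcal{D}$ once, evaluates $p$ on $2m$ words, and makes $m(kn)^{O(1)}$ other steps.
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_k$ be the rows of $A$.
For $0\le j\le k$, let $H_j$ be the source that draws $A$ once and labels each random $x$ with an independent $p(\ip{s_1}{x}\dots\ip{s_j}{x})$-coin.
The labels of $H_0$ are $\expected(g)$-coins and the labels of $H_k$ are $f_A(x)$.
Hence, if $h_j$ is the probability that $\mathcal{D}$ accepts $H_j$, then $|h_k-h_0|=\epsilon$.

For $|u|<k$ and $\sigma\in\Sigma$ we define
\[
\psi_u(\sigma)=p(u)+\frac{p(u\sigma)-p(u)}{\gamma}.
\]
The average of $\psi_u$ over $\Sigma$ is $p(u)$.
Let $\bar\psi_u(\sigma)$ be the point of $[0,1]$ nearest to $\psi_u(\sigma)$.
By the definition of the defect, $|\bar\psi_u(\sigma)-\psi_u(\sigma)|\le\delta(u)/\gamma$.

The algorithm draws $j\in\{1,\dots,k\}$ and $s_1,\dots,s_{j-1}$ at random.
For each of its examples $(x,y)$ it computes $u=\ip{s_1}{x}\dots\ip{s_{j-1}}{x}$ and labels $x$ with a $\bar\psi_u(y)$-coin.
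It then runs $\mathcal{D}$ on the relabeled examples.

If $y$ is random, then $\expected_y\,\psi_u(y)=p(u)$, which is the value used by $H_{j-1}$.
If the example is noisy with the secret $s$, then
\[
\expected_y\,\psi_u(y)=\gamma\,\psi_u(\ip{s}{x})+(1-\gamma)\,p(u)=p(u\ip{s}{x}),
\]
which is the value used by $H_j$ with $s_j=s$.
In both cases the labels are independent once the secrets and the vectors $x$ are fixed, and using $\bar\psi_u$ instead of $\psi_u$ changes the mean of a label by at most $\delta(u)/\gamma$.
For every $x\ne0$, the word $u$ is uniform over the choice of $s_1,\dots,s_{j-1}$.
Thus, for a fixed $j$, the sample given to $\mathcal{D}$ is within statistical distance
\[
m\bigl(\expected_{u\in\Sigma^{j-1}}\,\delta(u)/\gamma+q^{-n}\bigr)
\]
of $H_{j-1}$ in the first case and of $H_j$ in the second.
We average over $j$. The differences $h_j-h_{j-1}$ sum to $h_k-h_0$, and the lemma follows.
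\end{proof}

To use Lemma~\ref{l:noise} against large samples, we need a very small defect.
The obvious candidates do not have it.

\begin{example}[Abrupt functions]
Let $q=2$. If $u$ is such that the next letter decides the value of $g$ either way, then $\delta(u)=(1-\gamma)/2$.
For the majority of an odd number $k$ of bits, this happens before the last letter with probability $\Theta(k^{-1/2})$.
For a non-constant function that depends on only $j$ bits, it happens with probability at least $2^{1-j}$.
So the usual way of entering $\AC$, which is to apply a more complex function to polylogarithmically many bits, leaves at least an inverse quasi-polynomial defect.
\end{example}

\section{Circuits with a small defect}

In a function with a small defect, an unlikely label can become likely only gradually, and it cannot lose these gains at once.
This suggests keeping a counter, but constant-depth circuits cannot count.
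We use waiting times instead: an unfavorable letter will usually only postpone an event, and each unit of postponement will cost a small factor in probability.
We show the following.

\begin{theorem}\label{t:circuit}
For every sufficiently large $t$ there is a function $g_t\colon\Sigma^k\to\{0,1\}$ with $k=O(t^2)$ such that
\begin{enumerate}
\item $g_t$ is computed by a circuit of depth five with AND and OR gates, and by a deterministic finite automaton, both constructible in time $t^{O(1)}$,
\item $|\expected(g_t)-\frac12|\le\frac1{12}$, and $\expected(g_t)=\frac12$ if $q=2$,
\item $\defect(g_t)\le 2^{-\Omega(t)}$.
\end{enumerate}
\end{theorem}

The input of $g_t$ consists of $t$ blocks. We first assign a delay to each block, and then we combine the delays.

\subsection{Delays}

Let $\beta=\gamma/12$.
We define $\xi\colon\Sigma\to\{-1,0,1\}$ by $\xi(0)=-1$, $\xi(1)=1$, and $\xi(\sigma)=0$ for the other letters.
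The partial sums of $\xi$ along a random word form a recurrent random walk.
We fix a constant $\Delta$ such that this walk reaches $3$ within $\Delta$ steps with probability at least $1-\beta$. We put
\[
\kappa=\frac1{2\Delta},\qquad
\Lambda=\Bigl\lceil\frac{4\ln(4t\Delta)}{\kappa^2}\Bigr\rceil,\qquad
\rho=1-\frac1\Lambda,\qquad
\theta=\kappa\Lambda,\qquad
W=\Bigl\lceil\Lambda\ln\frac1\kappa\Bigr\rceil.
\]
Observe that $W=O(\log t)$ and $\rho^W\le\kappa$.

A \emph{block} is a word $v\in\Sigma^{t\Delta}$. Its \emph{score} at a position $0\le j\le t\Delta$ is
\[
Z_j(v)=\rho^j(\theta-2)+\sum_{l=0}^{\min(j,W)-1}\rho^l\,\xi(v[j-l]).
\]
The score starts just below $\theta$, drifts towards $0$, and depends only on the last $W$ letters.
Let $\tau(v)$ be the least $j$ with $Z_j(v)\ge\theta$, or $\infty$ if there is none.
The \emph{delay} of $v$ is
\[
d(v)=\lceil\tau(v)/\Delta\rceil\in\{1,\dots,t\}\cup\{\infty\}.
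\]

\begin{lemma}\label{l:delay}
There is $\alpha>0$, independent of $t$, such that the following hold.
\begin{enumerate}
\item A random block has delay $1$ with probability at least $1-\beta$.
\item A random block has delay $\infty$ with probability at least $\alpha$.
\item Consider blocks $v=u1z$ and $v'=u\sigma z$, where the word $u$ and the letter $\sigma$ are fixed and $z$ is random.
Then $d(v)\le d(v')$. Moreover, for every possible value $\ell<t$ of $d(v)$,
\[
\prob\bigl(d(v')\le\ell+1\mid d(v)=\ell\bigr)\ge1-\beta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The difference between $Z_{j+1}$ and $\rho Z_j+\xi(v[j+1])$ is the contribution of the letter that leaves the window, if there is one. Its absolute value is at most $\rho^W\le\kappa$.
If $Z_j<\theta$, then $\rho Z_j=Z_j-Z_j/\Lambda\ge Z_j-\kappa$, and hence
\[
Z_{j+1}\ge Z_j+\xi(v[j+1])-2\kappa.
\]
Over $\Delta$ steps the terms $2\kappa$ add up to $1$.
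So if $Z_j\ge\theta-2$ and the walk given by the next $\Delta$ letters reaches $3$, then the score reaches $\theta$ no later than that. We obtain:
\begin{itemize}
\item[($*$)] If $j\le(t-1)\Delta$, the first $j$ letters are fixed so that $Z_j\ge\theta-2$, and the other letters are random, then $\tau\le j+\Delta$ with probability at least $1-\beta$.
\end{itemize}
Part~1 is ($*$) for $j=0$.

For Part~2, fix a constant $j_0$ with $\sum_{j>j_0}e^{-\kappa^2j/4}\le\frac14$, and condition on the first $j_0$ letters being $0$.
These letters contribute only negatively, so $Z_j<\theta$ for $j\le j_0$.
For $j>j_0$, let
\[
V_j=\sum_{l<j}\rho^l=\Lambda(1-\rho^j)\ge\Lambda(1-e^{-j/\Lambda})\ge\tfrac12\min(j,\Lambda).
\]
To have $Z_j\ge\theta$, the random letters have to contribute at least $\theta(1-\rho^j)=\kappa V_j$.
The squares of their weights sum to at most $V_j$.
By Hoeffding's inequality, this has probability at most $e^{-\kappa^2V_j/2}$.
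The conditional probability that $\tau$ is finite is therefore at most
\[
\sum_{j>j_0}e^{-\kappa^2j/4}+t\Delta\,e^{-\kappa^2\Lambda/4}\le\tfrac12,
\]
and we can take $\alpha=q^{-j_0}/2$.

For Part~3, observe that $0\le Z_j(v)-Z_j(v')\le2$ for all $j$, and so $\tau(v)\le\tau(v')$.
Condition on $\tau(v)=j$, where $\lceil j/\Delta\rceil=\ell$, and on the first $j$ letters of $v$.
If $j\le|u|$, then $\tau(v')=j$.
Otherwise, $Z_j(v')\ge\theta-2$ and all the letters after position $j$ are still random.
By ($*$), we have $\tau(v')\le j+\Delta$ with probability at least $1-\beta$.
\end{proof}

\subsection{Cuts}

Consider a word made of $t$ blocks with delays $d_1,\dots,d_t$.
We think of block $i$ as a task that occupies the time slots $i,\dots,i+d_i-1$.
A number $r\in\{0,\dots,t\}$ is a \emph{cut} if
\[
i+d_i-1\le r\qquad\text{for all }1\le i\le r,
\]
that is, if all the tasks started by time $r$ are finished by time $r$. In particular, $0$ is a cut.
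We define $g$ as \emph{the last cut modulo $2$}.
The first block with an infinite delay plays the role of a bottom component: after it there are no more cuts, and the value is settled.

We use two properties of cuts.
First, a cut at $r$ or later requires $d_1,\dots,d_r$ to be finite. By Lemma~\ref{l:delay}(2),
\begin{equation}\label{e:late}
\prob(\text{there is a cut}\ge r)\le(1-\alpha)^r.
\end{equation}
Second, whether $r$ is a cut depends only on the first $r$ blocks, and the process restarts at each cut.
Indeed, if $r$ is a cut, then $r+r'$ is a cut if and only if $r'$ is a cut for the delays $d_{r+1},d_{r+2},\dots$

For $h\le t$, let $a_h$ be the probability that the last cut among $0,\dots,h$ is odd.

\begin{lemma}\label{l:balance}
If $t$ is sufficiently large and $t/2\le h\le t$, then $|a_h-\frac12|\le\beta$.
\end{lemma}

\begin{proof}
By~\eqref{e:late} we have $|a_h-a_{h-1}|\le(1-\alpha)^h\le\beta$.
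If $d_1=1$, then the process restarts at $1$, and the last cut among $0,\dots,h$ is odd with probability $1-a_{h-1}$.
By Lemma~\ref{l:delay}(1), this gives $|a_h-(1-a_{h-1})|\le\beta$.
The two bounds together imply $|2a_h-1|\le2\beta$.
\end{proof}

We now show that abrupt changes can be charged to late cuts.

\begin{lemma}\label{l:defect}
If $t$ is sufficiently large, then every word $u$ shorter than $t^2\Delta$ satisfies
\[
\delta(u)\le6q\cdot\prob(\text{there is a cut}>t/2\mid u),
\]
where conditioning on a word means that the input starts with it.
\end{lemma}

\begin{proof}
Assume that the letter following $u$ belongs to block $i$.
Let $b$ be the last cut among $0,\dots,i-1$, taken modulo $2$. It is determined by $u$.
Let $R$ be the first cut that is at least $i$, or $\infty$ if there is none. For $\sigma\in\Sigma$ we define
\[
e_\sigma=\prob(R<\infty\mid u\sigma),\qquad
y_\sigma=\prob(g\ne b\mid u\sigma).
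\]
We also put $\lambda=\sum_{\sigma}\prob(\text{there is a cut}>t/2\mid u\sigma)$. We have to show that $\delta(u)\le6\lambda$.

We first relate $y_\sigma$ to $e_\sigma$. If $R=\infty$, then $g=b$.
Condition on $u\sigma$ and on $R=r$, where $r\le t/2$.
Since $r\ge i$, the blocks after the $r$-th one are still random.
Thus $g\ne b$ with probability $a_{t-r}$ or $1-a_{t-r}$, which is within $\beta$ of $\frac12$ by Lemma~\ref{l:balance}.
The remaining case $t/2<R<\infty$ has probability at most $\lambda$. Hence
\begin{equation}\label{e:half}
|y_\sigma-e_\sigma/2|\le\beta e_\sigma+\lambda.
\end{equation}

Next we compare $e_\sigma$ with $e_1$.
Consider the inputs $w=u1z$ and $w'=u\sigma z$ with the same random $z$.
Their delays $d_1,\dots,d_t$ and $d'_1,\dots,d'_t$ agree outside block $i$, and $d_i\le d'_i$ by Lemma~\ref{l:delay}(3).
So every cut of $w'$ is a cut of $w$, and $e_\sigma\le e_1$.

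For the other direction, condition on $w$ having $R=r$, where $r\le t/2$, and on the values $d_1,\dots,d_r$, which determine this event.
Then $d_i\le r<t$.
The blocks are independent, so the conditioning affects block $i$ only through $d_i$, and it does not affect block $r+1$.
By Parts~3 and~1 of Lemma~\ref{l:delay}, with probability at least $1-2\beta$ we have both $d'_i\le d_i+1$ and $d_{r+1}=1$.
In this case the first $r+1$ tasks of $w'$ are finished by time $r+1$, and so $r+1$ is a cut of $w'$.
Since $w$ has $R\le t/2$ with probability at least $e_1-\lambda$, we get
\begin{equation}\label{e:repair}
(1-2\beta)e_1-\lambda\le e_\sigma\le e_1.
\end{equation}

By~\eqref{e:half} and~\eqref{e:repair}, every $y_\sigma$ is within $2\beta e_1+2\lambda$ of $e_1/2$.
The same holds for their average $y=\prob(g\ne b\mid u)$.
Using $e_1\le1$ and $\beta=\gamma/12\le1/12$, we obtain
\[
|y_\sigma-y|\le\frac{\gamma e_1}{3}+4\lambda
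\qquad\text{and}\qquad
\min(y,1-y)\ge\frac{e_1}{2}-2\beta e_1-2\lambda\ge\frac{e_1}{3}-2\lambda.
\]
If $b=0$, then $p(u)=y$ and $p(u\sigma)=y_\sigma$. If $b=1$, then $p(u)=1-y$ and $p(u\sigma)=1-y_\sigma$.
In both cases $\delta(u)\le4\lambda+2\gamma\lambda\le6\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:circuit}]
Lemma~\ref{l:balance} gives $|\expected(g)-\frac12|\le\beta\le\frac1{12}$.
Averaging Lemma~\ref{l:defect} over $u$ and using~\eqref{e:late} gives
\[
\defect(g)\le6q\,t^2\Delta\,(1-\alpha)^{t/2}=2^{-\Omega(t)}.
\]
For odd $q$ we take $g_t=g$.
For $q=2$ we add one letter in front and take $g_t(\sigma w)=\sigma\oplus g(w)$, which is exactly balanced.
Its defect at the empty word is $0$ because $\beta\le\gamma/2$, and its defect at $\sigma u$ equals the defect of $g$ at $u$.
This proves Parts~2 and~3.

For Part~1, the condition $Z_j\ge\theta$ depends on at most $W$ letters, so it is a DNF with at most $q^W=t^{O(1)}$ terms.
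The condition $d_i\le\ell$ is the disjunction of these conditions for block $i$ over $j\le\ell\Delta$, which is again a DNF.
The condition $C_r$ stating that $r$ is a cut is a conjunction of such DNFs, and so it has depth three. Finally,
\[
g=\bigvee_{r\text{ odd}}\Bigl(C_r\wedge\bigwedge_{r'>r}\neg C_{r'}\Bigr)
\]
has depth five.
For $q=2$ we let $r$ range over all of $0,\dots,t$ and add the test $\sigma\not\equiv r\pmod 2$ to the conjunction.

The automaton stores the position, the last $W$ letters, whether the score of the current block has reached $\theta$, the largest finishing time $i+d_i-1$ found so far, and the parity of the last cut.
For $q=2$ it also stores the first letter. It has $t^{O(1)}$ states.
Scores are rational numbers with $t^{O(1)}$ bits, so both constructions take time $t^{O(1)}$.
\end{proof}

\section{Pseudorandomness and learning}

We combine the two previous sections. From now on, $f_A(x)=g_t(Ax)$.

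\begin{theorem}\label{t:main}
There is $c>0$ such that the following holds for all sufficiently large $t$ and all $n\ge t$.
If an algorithm with running time $T$ uses $m$ examples and has advantage $\epsilon$ in the distinguishing problem for $f_A$,
then an algorithm with running time $T+mn^{O(1)}$ uses $m$ examples and has advantage at least $(\epsilon-m2^{-ct})/k$ in $\LPN_{q,\gamma}$.
\end{theorem}

\begin{proof}
The values $p(u)$ can be computed exactly in time $t^{O(1)}$ by backward induction over the automaton for $g_t$.
By Theorem~\ref{t:circuit}, we have $2(\defect(g_t)/\gamma+kq^{-n})\le2^{-ct}$ for some $c>0$ and all large $t$.
The claim follows from Lemma~\ref{l:noise}.
\end{proof}

\subsection{Pseudorandom functions}

\begin{corollary}\label{c:wprf}
Assume that binary LPN with some constant noise rate below $1/2$ has security $S(n)=n^{\omega(1)}$.
Then there is an explicit $\AC$ function $g$ of depth five such that $x\mapsto g(Ax)$, for $A\in\F_2^{O(n^2)\times n}$, is a weak pseudorandom function with security $\min(S,2^n)^{\Omega(1)}$.
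The same holds for square matrices $A$, with security $\min(S,2^{\sqrt n})^{\Omega(1)}$.
\end{corollary}

\begin{proof}
Let $S'=\min(S,2^{ct})^{1/3}$, and consider an attack on $f_A$ with running time $S'$ and advantage at least $1/S'$.
For large $n$ we have $m2^{-ct}\le1/(2S')$.
By Theorem~\ref{t:main}, there is an attack on LPN with running time $S'n^{O(1)}\le S$ and advantage at least $1/(2kS')\ge1/S$, a contradiction.
For the first claim we take $t=n$.
For the second we take $t=\Theta(\sqrt n)$ such that $k\le n$, and we let $g$ ignore the remaining rows.
\end{proof}

This solves Problem~\ref{p:wprf} under the assumption that LPN has security $2^{n^{\Omega(1)}}$.
If the algorithm of~\cite{BKW} is optimal up to the constant in the exponent, then the first function has security $2^{\Omega(n/\log n)}$.

Theorem~\ref{t:main} is also of interest under polynomial hardness.
Ding, Jain and Komargodski~\cite[Corollary~4.11]{DJK26} show that if there are weak pseudorandom functions in $\NC$, then there are pseudorandom functions in $\NC$, that is, ones secure against adversaries who choose the inputs.
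They apply this to LPN with noise rate $n^{-\epsilon}$~\cite[Corollary~6.3]{DJK26}.
Since noise can always be added to examples, the following assumption is weaker.

\begin{corollary}
If no polynomial-size circuit family has non-negligible advantage in binary LPN with some constant noise rate below $1/2$, then there are pseudorandom functions in $\NC$.
\end{corollary}

\begin{proof}
Take $t=n$. By Theorem~\ref{t:main}, polynomial-size adversaries have negligible advantage against $f_A$.
The map $(A,x)\mapsto g_t(Ax)$ is in $\AC[2]\subseteq\NC$, and longer outputs are obtained by using independent keys in parallel.
It remains to apply the transformation of~\cite{DJK26}.
\end{proof}

\subsection{Consequences for passive learning}

\begin{theorem}\label{t:learning}
Let $T(N)\le2^{N^{o(1)}}$ be non-decreasing.
Assume that $\AC\circ\MOD_q$ circuits of depth six have a predictor with running time $T(N)$ and success $2/3$.
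Then for every constant $\gamma$ there is an algorithm for $\LPN_{q,\gamma}$ whose running time and inverse advantage are at most $T(n^{O(1)})\cdot n^{O(1)}$.
For $q=2$, success $\frac12+1/T(N)$ is enough.
\end{theorem}

\begin{proof}
Take $t=n$, and first let $q=2$.
For every $A$, the function $f_A$ has a circuit of size $N=n^{O(1)}$ with one layer of $\MOD_2$ gates below five layers of AND and OR gates.
Given $m=T(N)+1$ examples, we run the predictor for at most $T(N)$ steps, using the last example as the fresh input. We accept if the guess is correct.
On examples labeled by $f_A$ we accept with probability at least $\frac12+1/T(N)$, and on independent fair labels with probability at most $\frac12$.
Since $T(N)\le2^{n^{o(1)}}$, we have $m2^{-cn}\le1/(2T(N))$ for large $n$, and Theorem~\ref{t:main} gives the claim.

For odd $q$, we encode each coordinate of $x$ by a random $n$-bit string whose sum is congruent to that coordinate modulo $q$.
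The sum of $n$ random bits is within $2^{-\Omega(n)}$ of uniform modulo $q$.
Hence the $m$ encoded inputs are jointly within statistical distance $mn2^{-\Omega(n)}=o(1)$ of uniform.
Each test $\ip{s_j}{x}=\sigma$ is a single $\MOD_q$ gate over the encoding, with repeated wires and constants, so the target again has depth six and size $n^{O(1)}$.
The same test now accepts with probability at least $\frac23-o(1)$ on examples labeled by $f_A$.
On independent labels it accepts with probability at most $\frac7{12}$, by Theorem~\ref{t:circuit}(2).
We conclude by Theorem~\ref{t:main}.
\end{proof}

Thus the answer to Problem~\ref{p:learning} is negative, unless $\LPN_{q,\gamma}$ has quasi-polynomial attacks for every constant $\gamma$.
If $\LPN_{q,\gamma}$ has security $2^{n^{\Omega(1)}}$ for some $\gamma$, then $\AC[q]$ cannot be learned passively even in time $2^{N^{o(1)}}$, although it can be learned actively in quasi-polynomial time.

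\subsection{Finite automata}

We finally return to automata.
Pitt~\cite{Pitt} asked whether deterministic finite automata (DFA) are learnable under the uniform distribution.
Daniely and Vardi~\cite{DV} excluded polynomial time, assuming local pseudorandom generators of arbitrary polynomial stretch.
Our construction gives hardness under LPN, and it reaches beyond quasi-polynomial time.

\begin{corollary}
Theorem~\ref{t:learning} for $q=2$ also holds for DFA over $\{0,1\}$ in place of circuits, where $N$ bounds the number of states and the common length of the examples.
\end{corollary}

\begin{proof}
Give each row its own input, that is, consider
$f'_A(x_1\dots x_k)=g_t(\ip{s_1}{x_1}\dots\ip{s_k}{x_k})$.
This function is computed by a DFA with $n^{O(1)}$ states, which stores the position, the current partial inner product, and the state of the automaton for $g_t$.
In the proof of Lemma~\ref{l:noise}, we use the given vector as $x_j$ and draw the other vectors at random.
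The word $u$ is uniform unless one of these vectors is zero, so the only change is that $q^{-n}$ becomes $kq^{-n}$.
Hence Theorem~\ref{t:main} holds for $f'_A$, and the proof of Theorem~\ref{t:learning} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABGKR} A.~Akavia, A.~Bogdanov, S.~Guo, A.~Kamath, and A.~Rosen. Candidate weak pseudorandom functions in $\AC\circ\MOD_2$. In \emph{ITCS}, 2014.

\bibitem{BPR} A.~Banerjee, C.~Peikert, and A.~Rosen. Pseudorandom functions and lattices. In \emph{EUROCRYPT}, 2012.

\bibitem{BFKL} A.~Blum, M.~Furst, M.~Kearns, and R.~Lipton. Cryptographic primitives based on hard learning problems. In \emph{CRYPTO}, 1993.

\bibitem{BKW} A.~Blum, A.~Kalai, and H.~Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. \emph{J.~ACM}, 50(4), 2003.

\bibitem{BR} A.~Bogdanov and A.~Rosen. Pseudorandom functions: three decades later. In \emph{Tutorials on the Foundations of Cryptography}. Springer, 2017.

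\bibitem{BCGIKS20} E.~Boyle, G.~Couteau, N.~Gilboa, Y.~Ishai, L.~Kohl, and P.~Scholl. Correlated pseudorandom functions from variable-density LPN. In \emph{FOCS}, 2020.

\bibitem{BCGIKS21} E.~Boyle, G.~Couteau, N.~Gilboa, Y.~Ishai, L.~Kohl, and P.~Scholl. Low-complexity weak pseudorandom functions in AC0[MOD2]. In \emph{CRYPTO}, 2021.

\bibitem{CIKK} M.~Carmosino, R.~Impagliazzo, V.~Kabanets, and A.~Kolokolova. Learning algorithms from natural proofs. In \emph{CCC}, 2016.

\bibitem{DV} A.~Daniely and G.~Vardi. From local pseudorandom generators to hardness of learning. In \emph{COLT}, 2021.

\bibitem{DJK25} Y.~Ding, A.~Jain, and I.~Komargodski. A new approach for LPN-based pseudorandom functions: low-depth and key-homomorphic. In \emph{STOC}, 2025. Cryptology ePrint Archive 2025/898.

\bibitem{DJK26} Y.~Ding, A.~Jain, and I.~Komargodski. Pseudorandom functions in $\NC$ from LWE/LPN/CDH (or: how to build low-depth PRFs, generically). arXiv:2608.25213, 2026.

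\bibitem{Horstein} M.~Horstein. Sequential transmission using noiseless feedback. \emph{IEEE Trans.\ Inf.\ Theory}, 9(3), 1963.

\bibitem{Kharitonov} M.~Kharitonov. Cryptographic hardness of distribution-specific learning. In \emph{STOC}, 1993.

\bibitem{Kim} S.~Kim. Key-homomorphic pseudorandom functions from LWE with small modulus. In \emph{EUROCRYPT}, 2020.

\bibitem{LMN} N.~Linial, Y.~Mansour, and N.~Nisan. Constant depth circuits, Fourier transform, and learnability. \emph{J.~ACM}, 40(3), 1993.

\bibitem{MO} J.~Michaliszyn and J.~Otop. Approximate learning of limit-average automata. In \emph{CONCUR}, 2019.

\bibitem{Pitt} L.~Pitt. Inductive inference, DFAs, and computational complexity. In \emph{Analogical and Inductive Inference}, 1989.

\bibitem{Regev} O.~Regev. On lattices, learning with errors, random linear codes, and cryptography. \emph{J.~ACM}, 56(6), 2009.

\bibitem{Vardi} G.~Vardi. Hardness of learning juntas and decision trees from subexponential LWE. arXiv:2611.41514, 2026.

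\bibitem{YS} Y.~Yu and J.~Steinberger. Pseudorandom functions in almost constant depth from low-noise LPN. In \emph{EUROCRYPT}, 2016.

\end{thebibliography}

\end{document}
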